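\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The Toledo invariant, and minimal models of Hilbert modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the minimal model of every non-rational Hilbert modular surface, for all real quadratic fields and all genera. This proves a conjecture going back to Hirzebruch, Van de Ven and Zagier. We also prove van der Geer's conjecture that such a surface has a canonical divisor made of modular curves and resolution curves. A reflective modular form of weight two reduces the problem to totally geodesic curves, which we control through their Toledo invariant and the adjunction formula.
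\end{abstract}

\section{Introduction and Preliminaries}\label{intro}

A smooth projective surface is minimal if it contains no exceptional curve, that is, no smooth rational curve of self-intersection $-1$. A surface of non-negative Kodaira dimension has a unique minimal model, characterized by the nefness of its canonical divisor, see \cite{BHPV}. To describe this model one has to know all the curves to be contracted.

For Hilbert modular surfaces, this problem goes back to their classification by Hirzebruch--Van de Ven \cite{HV} and Hirzebruch--Zagier \cite{HZ77}. These authors found exceptional curves among the modular curves $F_N$ with small $N$. They contracted them, together with some curves lying over elliptic points, and obtained a surface $Y^0$. The \emph{minimality conjecture} says that $Y^0$ is minimal whenever it is not rational, see \cite[Chapter VII]{vdG}. Van der Geer proposed the stronger statement that the canonical divisor is a positive rational combination of curves $F_N$ and resolution curves \cite[Conjecture VII.7.13]{vdG}.

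Early cases of minimality are due to van der Geer and Van de Ven \cite{GV}. The known cases of van der Geer's conjecture are collected in \cite[Remark 2.10]{BP}, and they concern the principal genus and the genus of the different. For these two genera it holds for surfaces not of general type, and by Freitag \cite{Fre} when the discriminant satisfies $D\not\equiv1\pmod 8$. When $D\equiv1\pmod8$, Hermann \cite{Her87,Her89} proved it if $D$ has a divisor $\not\equiv1\pmod 8$, or if $D=(m^2-8)/n^2$ with $m\equiv7\pmod8$.

Here we prove both conjectures for every discriminant and every genus. The surfaces in question are the following. Let $\K$ be the real quadratic field of discriminant $D$, with ring of integers $\OO$ and conjugation $\nu\mapsto\nu'$, and let $\HH$ be the upper half plane.

\begin{defn}
For a fractional ideal $M$ of $\K$, let
\[
\Gamma=\Gamma_M=\left\{\sm abcd\in\SL_2(\K):\ a,d\in\OO,\ b\in M,\ c\in M^{-1}\right\}.
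\]
The Hilbert modular surface $Y$ is the minimal resolution of the Baily--Borel compactification of $\HH^2/\Gamma$. The curves lying over the singular points are called resolution curves.
\end{defn}

We show that if $Y$ is not rational, then there is a cusp form of weight two whose zeros all lie on curves $F_N$ with $N\le D/5$. We deduce that the only modular curves contracted in the minimal model are the components of $F_1,F_2,F_3,F_4$, and of $F_9$ when $3\mid D$. All other contracted curves lie over elliptic points. The precise statements are Theorems \ref{canonical} and \ref{main}.

Our treatment of curves resembles Di Cerbo's computation of Seshadri constants on fake projective planes \cite{DC}. He expresses the canonical degree of a curve through its Toledo invariant, compares the result with adjunction, and uses arithmetic to deal with the totally geodesic curves. A fake projective plane has no such curves, so that Toledo's inequality is strict there. In our problem the alternative goes the other way: every curve which can be contracted turns out to be totally geodesic, and we use the case of equality.

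This reduction needs a second tool, a reflective modular form found by Scheithauer \cite{Sch} and Gritsenko--Wang \cite{GW}. Looking for cusp forms with known zeros is the strategy of the earlier work on the conjecture. Restricting a reflective form to a sublattice is also a known way to obtain pluricanonical forms, see for instance \cite{GHS}. The new point is that a single form works for all non-rational Hilbert modular surfaces but two. For those two, we find a canonical divisor by adding up Toledo invariants.

Sections \ref{HMS} and \ref{Tol} fix notation and recall standard facts. In Section \ref{curves} we compute the canonical degree of modular curves and construct $Y^0$. Section \ref{divisors} produces the canonical divisor, and Section \ref{final} contains the proof of minimality.

\subsection{Hilbert Modular Surfaces}\label{HMS}

The facts in this section can be found in \cite{Hir} and \cite{vdG}. The surface $Y$ is regular, and it depends only on $D$ and on the genus of $M$. Let $m$ be the norm of $M$. Then $Q(\nu)=\nu\nu'/m$ is a primitive integral quadratic form of discriminant $D$ on $M$. If it represents a positive square, the genus is principal. For any quadratic form called $Q$ we write $(x,y)=Q(x+y)-Q(x)-Q(y)$.

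By \cite[Theorem VII.3.3]{vdG}, the surface $Y$ is rational exactly when
\begin{equation}\label{rational}
D\le17,\quad\text{or the genus is principal and } D\in\{21,24,28,33,60\}.
\end{equation}
\emph{From now on $Y$ is not rational.} Thus $D\ge21$ and $\kappa(Y)\ge0$. On any smooth surface birational to $Y$, adjunction shows that an irreducible curve of negative canonical degree is exceptional, and distinct exceptional curves are disjoint. We write $Y_{105}$ and $Y_{120}$ for the surfaces of the principal genus with $D=105$ and $D=120$.

The elliptic points have type $(2;1,1)$, $(3;1,1)$ or $(3;1,-1)$. They are resolved respectively by a $(-2)$-curve, which we call an $E_2$-curve, by a $(-3)$-curve, which we call an $E_3$-curve, and by two $(-2)$-curves meeting in a point.

A cusp $(a:c)$ can be moved to $\infty$, at the cost of replacing $M$ by $M\mathfrak b^{-2}$ with $\mathfrak b=a\OO+cM$. The cusp $\infty$ is resolved by a cycle of rational curves $S_i$. These correspond, modulo squares of units, to the lattice points $\mu_i$ on the boundary of the convex hull of the totally positive elements of $M$. Consecutive points form a basis of $M$, and $\mu_{i-1}+\mu_{i+1}=b_i\mu_i$ with $b_i\ge2$. Put $n_i=Q(\mu_i)$ and $r_i=(\mu_i,\mu_{i+1})$. These are positive integers, and
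\begin{equation}\label{cusp}
K_Y\cdot S_i=b_i-2,\qquad r_i^2=D+4n_in_{i+1},\qquad r_{i-1}+r_i=2n_ib_i.
\end{equation}

Let $S$ be the sum of the curves over all the cusps, and $B$ the sum of the $E_3$-curves. Let $\LL$ be the $\Q$-line bundle of modular forms of weight two. It has degree zero on resolution curves, and
\begin{equation}\label{KY}
K_Y\equiv\LL-S-\tfrac13B,\qquad K_Y\cdot\LL=\LL^2=4\zeta_\K(-1).
\end{equation}
If $f$ is a cusp form of weight two, then $f\,dz_1\wedge dz_2$ extends to a holomorphic form on $Y$.

We also need the orthogonal description of $\Gamma$. Let $U$ be the hyperbolic plane, and set
\[
L=\left\{h=\sm{mp_1}{\nu}{\nu'}{p_2}:\ p_1,p_2\in\Z,\ \nu\in M\right\},\qquad Q(h)=-\det(h)/m.
\]
Then $L\cong U\oplus M$ has signature $(2,2)$ and determinant $D$. Its dual $L^\vee$ is obtained by allowing $\nu\in M/\sqrt D$. The group $\Gamma$ acts on $L$ by $g\cdot h=gh\,{}^tg'$, and it acts trivially on $L^\vee/L$. Indeed, this is immediate for unipotent triangular matrices, and these generate the group after localizing at any prime. For $z\in\HH^2$, the vector $Z(z)=\sm{z_1z_2}{z_1}{z_2}{1}\in L\otimes\C$ satisfies $Q(Z)=0$, $(Z,\overline Z)>0$ and
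\begin{equation}\label{period}
g\cdot Z(z)=(cz_1+d)(c'z_2+d')\,Z(gz).
\end{equation}
Moving another cusp to $\infty$ amounts to choosing another splitting $L=U\oplus M_1$.

\subsection{Toledo Invariant and modular curves}\label{Tol}

Let $C\subset Y$ be an irreducible curve which is not a resolution curve. The normalization of the corresponding curve in the orbifold $\HH^2/\Gamma$ has the form $\HH/\Gamma_C$, and it comes with an equivariant holomorphic map $\HH\to\HH^2$. Let $g$ be its genus, $s$ its number of cusps, and $e_2,e_3$ its numbers of points of order $2,3$. If $\omega_1,\omega_2$ are the area forms of curvature $-1$ on the two factors, the Toledo invariant of $C$ is
\[
T(C)=\frac1{2\pi}\int_C(\omega_1+\omega_2)=\LL\cdot C.
\]
In this setting the analogue of Toledo's inequality \cite{Tol} reads
\begin{equation}\label{toledo}
0<T(C)\le2\left(2g-2+s+\tfrac12e_2+\tfrac23e_3\right).
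\end{equation}
Equality holds if and only if $C$ lifts to the graph of an automorphism of $\HH$. Both assertions follow from the Schwarz--Pick lemma and the Gauss--Bonnet formula.

Let $X\in L^\vee$ be primitive with $Q(X)=-N/D<0$. Then $N$ is an integer and
\[
\HH_X=\{z\in\HH^2:(Z(z),X)=0\}
\]
is such a graph. The closure of its image in $Y$ is called a \emph{modular curve}, and $F_N$ is the union of the modular curves with a given $N$. For a modular curve, $\Gamma_C$ is the stabilizer of $\HH_X$ in $\Gamma/\{\pm1\}$, and equality holds in \eqref{toledo}.

\section{Curves on Hilbert modular surfaces}\label{curves}

In this section we turn the equality in \eqref{toledo} into a formula for the canonical degree, and use it to decide which modular curves can be contracted. In substance this material is classical, see \cite{HZ76,HZ77} and \cite[Chapters V and VII]{vdG}. In particular, the list of exceptional modular curves is found in \cite[Theorem VII.7.11]{vdG}. We give proofs, since they become short under the bound $5N\le D$ provided by Section \ref{divisors}.

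Let $C$ be a component of $F_N$, and move one of its cusps to $\infty$. Then $X$ has $p_2=0$ and $\nu=\pm k\mu/\sqrt D$, where $\mu\in M$ is primitive and totally positive, $k\ge1$ and $\gcd(k,p_1)=1$. If $\mu,\mu\omega$ is a basis of $M$, we obtain
\begin{equation}\label{branch}
\HH_X=\{(\mu\tau+\xi,\mu'\tau+\xi'):\tau\in\HH\},\qquad \xi=j\mu\omega/k,\quad\gcd(j,k)=1.
\end{equation}
With $n=Q(\mu)$ we have $N=nk^2$. We call $(n,k)$ the \emph{type} of the cusp. For given $\mu$ and $k$, the possible branches correspond to the classes $j\in(\Z/k)^\times$.

Write $\mu=\alpha_1\mu_i+\alpha_2\mu_{i+1}$ with $\alpha_1>0$ and $\alpha_2\ge0$. In the toric chart given by $\mu_i,\mu_{i+1}$, the branch is $t\mapsto(c_1t^{\alpha_1},c_2t^{\alpha_2})$ with $t=e^{2\pi\sqrt{-1}\tau}$. Hence it meets $S$ with multiplicity $\ell=\alpha_1+\alpha_2$. If $\ell\ge2$, it passes through a node of $S$. If $\ell=1$, it meets $S_i$ at the smooth point of $S$ with coordinate $e^{\pm2\pi\sqrt{-1}j/k}$, and no other modular branch passes through that point. Let
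\[
\delta(C)=\sum(\ell-1),
\]
the sum being over the cusps of $\Gamma_C$.

\begin{prop}\label{degree}
Every modular curve satisfies
\[
K_Y\cdot C=4g-4+s+e_2+e_3-\delta(C).
\]
\end{prop}

\begin{proof}
In disc coordinates centered at an elliptic point, a modular branch is a line $w_2=cw_1$ with $|c|=1$. For the types $(2;1,1)$ and $(3;1,1)$ this line is invariant, and its image meets the resolution curve transversally, at a point which determines $c$. For the type $(3;1,-1)$ the line is not invariant, and its image passes through the common point of the two $(-2)$-curves. Thus $B\cdot C=e_3$. Since $S\cdot C=s+\delta(C)$, the formula follows from \eqref{KY} and the equality in \eqref{toledo}.
\end{proof}

To apply it we need the group $\Gamma_C$.

\begin{lem}\label{group}
Assume that $D\nmid4N$ and that $C$ has the cusp \eqref{branch}. Write $Q(x\mu+y\mu\omega)=nx^2+\beta xy+\gamma y^2$. Then $\Gamma_C$ is conjugate to $\Delta/\{\pm1\}$, where
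\[
\Delta=\left\{\sm a b{nc}d\in\Gamma_0(n):\ d-a\equiv j\beta c,\quad b\equiv-j^2\gamma c\pmod k\right\}.
\]
The index of $\Delta$ in $\Gamma_0(n)$ is at least $k$. If $n=1$, then $\Delta$ is the preimage of a subgroup of $\SL_2(\Z/k)$ isomorphic to the norm one group of $\OO/k\OO$.
\end{lem}

\begin{proof}
An element of $\Gamma$ preserving $\HH_X$ sends $X$ to $\pm X$. The minus sign would give $2X\in L$, hence $D\mid4N$. So we must compute the stabilizer of $X$.

Rescale $M$ so that $\mu=1$. Then $n\omega^2=\beta\omega-\gamma$, $\OO=\Z+\Z n\omega$ and $M^{-1}\cap\Q=n\Z$. The stabilizer of $X$ in $\SL_2(\K)$ consists of the matrices
\[
\sm1\xi01\sm a{b_0}{c_0}d\sm1{-\xi}01=\begin{pmatrix}a+c_0\xi&b_0+(d-a)\xi-c_0\xi^2\\c_0&d-c_0\xi\end{pmatrix}
\]
with $\sm a{b_0}{c_0}d\in\SL_2(\Q)$. For such a matrix to lie in $\Gamma$, the diagonal and lower left entries require $a,d\in\Z$ and $c_0=nkc$ with $c\in\Z$. The upper right entry is then
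\[
b_0+j^2\gamma c/k+j(d-a-j\beta c)\omega/k.
\]
It lies in $M$ exactly when $b=kb_0$ is an integer and the two congruences hold.

The cusp $\infty$ has width $k$ for $\Delta$, which bounds the index. If $n=1$, the congruences define the ring generated modulo $k$ by $\sm0{-j^2\gamma}1{j\beta}$, and this ring is isomorphic to $\OO/k\OO$.
\end{proof}

The next lemma restricts the intersections of modular curves away from the cusps.

\begin{lem}\label{meet}
Suppose that distinct discs $\HH_{X_1}$ and $\HH_{X_2}$, belonging to $F_{N_1}$ and $F_{N_2}$, meet at $z$. Then
\[
4N_1N_2-t^2=Dd
\]
for integers $t$ and $d\ge3$ with $d\equiv0,3\pmod4$. If $d=3$, then $z$ is an elliptic point of type $(3;1,1)$.
\end{lem}

\begin{proof}
Put $t=D\cdot(X_1,X_2)\in\Z$. The vectors $X_1,X_2$ span a negative definite lattice of determinant $(4N_1N_2-t^2)/D^2$. Let $\iota$ be its index in its saturation in $L^\vee$. Its orthogonal complement $P$ in $L$ is an even positive definite binary lattice, of determinant $(4N_1N_2-t^2)/(D\iota^2)$. So we take $d=\iota^2\det P$.

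If $d=3$, then $P$ has a basis $h_1,h_2$ with $Q(h_1)=Q(h_2)=1$ and $(h_1,h_2)=-1$. Multiplying out, one finds that the matrix $h_1h_2^{-1}$ lies in $\Gamma$, has trace $-1$, and acts on $L$ as the product of the reflections in $h_1$ and $h_2$. It therefore has order three and preserves both discs. So it fixes $z$, with equal rotation angles in the two factors.
\end{proof}

\begin{defn}
A modular curve is \emph{basic} if it is a component of $F_N$ with $N\le4$, or if $3\mid D$ and it is a component of $F_9$.
\end{defn}

\begin{prop}\label{basic}
Basic curves are exceptional and have $\delta(C)=0$. Their invariants are as follows.
\[
\begin{array}{l|c|c}
&(s,e_2,e_3)&T(C)\\\hline
N=1&(1,1,1)&1/3\\
N=2,\text{ or }N=4\text{ with }2\mid D&(2,1,0)&1\\
N=3,\text{ or }N=9\text{ with }3\mid D&(2,0,1)&4/3\\
N=4\text{ with }D\equiv1\ (\mathrm{mod}\ 8)&(3,0,0)&2\\
N=4\text{ with }D\equiv5\ (\mathrm{mod}\ 8)&(1,0,2)&2/3
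\end{array}
\]
\end{prop}

\begin{proof}
The even ternary lattice $L\cap X^\perp$ is indefinite, of determinant $\pm2N$. It is therefore isotropic at every place not dividing $N$. At most one prime divides $N$, so by Hilbert reciprocity it is isotropic over $\Q$. Hence $C$ has a cusp. Since $D\nmid4N$, Lemma \ref{group} applies.

If $k=1$ we get $\Gamma_0(N)$. Here $D=\beta^2-4N\gamma$, so $N=4$ forces $D\equiv1\pmod8$, and $N=9$ is incompatible with $3\mid D$. For the type $(1,2)$ we get $\Gamma(2)$, the subgroup of index two in $\SL_2(\Z)$, or a conjugate of $\Gamma_0(2)$, according as $2$ is split, inert or ramified. For the type $(1,3)$ with $3\mid D$ we get a conjugate of $\Gamma_0(3)$. This gives the table, with $g=0$. Proposition \ref{degree} now gives $K_Y\cdot C=-1-\delta(C)$, so $C$ is exceptional and $\delta(C)=0$.
\end{proof}

In the range that concerns us, the converse holds.

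\begin{prop}\label{converse}
A component $C$ of $F_N$ with $5N\le D$ and $K_Y\cdot C<0$ is basic.
\end{prop}

\begin{proof}
The curve $C$ is exceptional. Hence it is smooth, $g=0$, and
\begin{equation}\label{three}
s+e_2+e_3=3+\delta(C).
\end{equation}
If $s=0$, the right side of \eqref{toledo} is not positive. So $C$ has cusps. If one of them has type $(n,k)$, then $\Gamma_0(n)$ has genus zero by Lemma \ref{group}. Thus $n\le10$ or $n\in\{12,13,16,18,25\}$.

We first show that $\delta(C)=0$. Consider a cusp with $\ell\ge2$. Then
\[
n=\alpha_1^2n_i+\alpha_1\alpha_2r_i+\alpha_2^2n_{i+1}\ge r_i+2,\qquad 5nk^2\le D\le r_i^2-4\le n(n-4).
\]
In particular $n\ge4+5k^2$. If $k\ge2$, this forces $n=25$, $r_i=23$ and $D=525$, which is not a field discriminant. If $\ell\ge3$, then $n\ge2r_i+5$, so $r_i\le10$ and $10r_i+25\le r_i^2-4$, which is absurd. Hence $k=1$ and $\ell=2$. The value $n=9$ would give $D=45$. The value $n=10$ would give $D=60$ and $n_i=1$, against \eqref{rational}. So $\Delta=\Gamma_0(N)$ with $N=12,13,16,18,25$, and \eqref{three} gives $\delta(C)=3,3,3,5,5$ respectively.

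On the other hand, we have just seen that $\delta(C)$ is at most the number of cusps with $k=1$. Normalize $\mu=1$ and $\xi=0$, and consider the cusp $a/c$ of $\Gamma_0(N)$, where $c\mid N$. Put $e=\gcd(c,N/c)$. The width of this cusp is $N/(ce)$, and $\mathfrak b=\Z+\Z c\omega$ has norm $c/N$. Dividing the square of the width by the norm of $M\mathfrak b^{-2}$, we see that the type is $(N/e^2,e)$. So there are respectively $4,2,2,4,2$ cusps with $k=1$, and only $N=12$ survives.

In that case $n_i+r_i+n_{i+1}=12$ and $D\ge60$, which gives $D=73$ and $\{n_i,n_{i+1}\}=\{1,2\}$. This field has narrow class number one, so exactly one component of $S$ has $n_i=1$. The smooth curve $C$ passes at most once through each of the two nodes on this component. Hence $\delta(C)\le2$, a contradiction.

Thus $s+e_2+e_3=3$. The index of $\Delta$ in $\SL_2(\Z)$ is $3T(C)=6-3e_2-2e_3$. It is at most $6$, and if it equals $6$ then $\Delta$ has no elliptic elements. If $k=1$, this gives $N\le4$, since $\Gamma_0(5)$ has elliptic elements. If $k\ge2$, then either $(n,k)=(2,2)$, or $n=1$ and $k\le6$.

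For the type $(2,2)$, the group $\Delta$ must have index two in $\Gamma_0(2)$. Then $\beta$ is even, $\gamma$ is odd, and $\Delta$ contains the elliptic element $\sm1{-1}2{-1}$, which is impossible.

For $n=1$, we count the elements of norm one in $\OO/k\OO$. When $k=3$ the index is $12$, $6$ or $4$, according as $3$ is split, inert or ramified. When $k=4,5,6$ it is at least $8$, except that it is $6$ for $k=4$ and $D\equiv4\pmod8$. In both cases of index $6$, we can choose $\omega$ with $\beta\equiv0$ and $\gamma\equiv1\pmod k$, and then $\sm0{-1}10\in\Delta$. This leaves $k=2$, and $k=3$ with $3\mid D$. So $C$ is basic.
\end{proof}

We now construct $Y^0$. The basic curves are disjoint, so we can contract them all. Afterwards no curve has canonical degree less than $-1$, and exceptional curves are still disjoint. It follows that an $E_2$-curve meets at most one basic branch, an $E_3$-curve meets at most two, and no basic curve passes over a point of type $(3;1,-1)$.

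The $E_2$-curves which meet basic curves have now become exceptional, and we contract them as well. After this, an $E_3$-curve which met $F_1$ has negative canonical degree. The degree must be $-1$, so this curve met only one basic branch, and we contract it too. One surface needs a further step.

\begin{lem}\label{count}
On $Y_{105}$ and $Y_{120}$, the curves $F_1$ and $F_9$ have four components each. The curve $F_4$ has four components on $Y_{105}$ and two on $Y_{120}$. On $Y_{105}$, each $E_3$-curve meeting $F_9$ meets exactly two of its components.
\end{lem}

\begin{proof}
Both fields have class number two, narrow class group $(\Z/2)^2$, and a totally positive fundamental unit. So there are two cusps, and at both we may take $M=\OO$. The totally positive generators of an ideal, if there are any, form two orbits under squares of units. Hence there are four modular branches of type $(1,1)$, four of type $(1,2)$ and eight of type $(1,3)$. For $D=105$ there are also eight of type $(4,1)$, coming from $(11\pm\sqrt{105})/2$. Dividing by the values of $s$ in Proposition \ref{basic} gives the numbers of components.

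By Prestel's formula \cite{Pre}, the surface $Y_{105}$ has $3h(-35)=6$ elliptic points of order three. Four of them lie on $F_1$. Each of the four components of $F_9$ meets an $E_3$-curve over one of the other two, and no $E_3$-curve meets more than two components.
\end{proof}

\begin{defn}\label{Y0}
The morphism $\pi:Y\to Y^0$ contracts the basic curves, the $E_2$-curves which meet them, and the $E_3$-curves which meet $F_1$. On $Y_{105}$ it also contracts the two $E_3$-curves which meet $F_9$.
\end{defn}

The surface $Y^0$ is smooth. Write $K_Y=\pi^*K_{Y^0}+R$. Denoting basic curves by $C$ and $C'$, the connected components of $R$ are
\begin{equation}\label{R}
4C+2E_2+E_3,\qquad 2C+E_2,\qquad 2C+2C'+E_3,\qquad C.
\end{equation}
The first occurs for $F_1$, the second for the other basic curves with $e_2=1$, the third for $F_9$ on $Y_{105}$, and the last in all remaining cases. Every effective canonical divisor of $Y$ is the sum of $R$ and an effective divisor.

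\begin{prop}\label{nef}
Let $E$ be an irreducible curve not contained in $R$. Assume that $E$ is a resolution curve, or that $Y\ne Y_{105}$ and $E$ is a component of $F_N$ with $5N\le D$. Then $(K_Y-R)\cdot E\ge0$.
\end{prop}

\begin{proof}
\emph{Modular curves.} By Proposition \ref{converse}, it is enough to show that $E$ misses $R$. Basic branches have $\ell=1$, so $E$ does not meet them on $S$. Suppose that $E$ and a basic component of $F_{N_1}$ have branches through the same point $z\in\HH^2$. Lemma \ref{meet} gives $5d\le4N_1$. So either $N_1=4$ and $d=3$, or $N_1=9$ and $d\le7$. In the second case $3\mid D$ gives $3\mid t$ and then $3\mid d$, so again $d=3$. Therefore the two branches meet an $E_3$-curve at different points. This $E_3$-curve is not in $R$, because we have excluded $N_1=1$.

\emph{Curves over elliptic points.} The $(-2)$-curves outside $R$ miss $R$. If $E$ is an $E_3$-curve, then $K_Y\cdot E=1$, and the basic curves meeting $E$ have coefficient one in $R$. We must rule out two basic branches on $E$. They would have $N_1\le N_2$ in $\{3,4,9\}$, with $3D\le4N_1N_2$. As $D\ge21$, we have $N_2\in\{4,9\}$. The corresponding curve has a cusp with $n\in\{1,4\}$, so the genus is principal. If $N_2=4$, then $D=21$, against \eqref{rational}. If $N_2=9$, then $3\mid D$, and \eqref{rational} leaves only $N_1=9$ and $D\in\{57,69,93,105\}$. But $D$ divides a positive number $324-t^2$ with $3\mid t$, and this forces $D=105$. In that case $E$ lies in $R$.

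\emph{Curves over cusps.} Let $E=S_i$. We need $b_i-2\ge R\cdot S_i$. This is clear if $n_i\ge5$, since then $R\cdot S_i=0$.

If $n_i=1$, the genus is principal. The curve $S_i$ meets one branch of $F_1$, one of $F_4$ and two of $F_9$. By \eqref{cusp}, $b_i$ is at least the smallest integer $r>\sqrt D$ with $r\equiv D\pmod2$. Using \eqref{rational} and \eqref{R} we obtain the following table, in which $D=105$ is treated separately.
\[
\begin{array}{c|cccc|c}
\gcd(D,6)&1&2&3&6&\\\hline
D&\ge29&\ge40&\ge57&\ge120&105\\
b_i&\ge7&\ge8&\ge9&\ge12&\ge11\\
R\cdot S_i&5&6&7&8&9
\end{array}
\]

If $n_i=2,3,4$, then $R\cdot S_i=2,1,1$ respectively, and failure would mean $b_i\le3,2,2$. One of $r_{i-1},r_i$ would then be at most $6,6,7$, where we use that $D$ is odd if $n_i=4$. Since $D\ge21$, \eqref{cusp} gives $D=28,24,33$, with $n_{i-1}=1$ or $n_{i+1}=1$. These surfaces are rational.
\end{proof}

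\section{Canonical divisors of Hilbert modular surfaces}\label{divisors}

In this section we find a canonical divisor supported on the curves studied above. Let
\[
A_4=\{u\in\Z^5:u_1+\dots+u_5=0\},
\]
with the standard product $\langle\ ,\ \rangle$ and with $q(u)=\langle u,u\rangle/2$. The sublattice $5A_4^\vee$ consists of the vectors of $A_4$ whose coordinates are all congruent modulo $5$. The minimum of $q$ on $A_4^\vee\setminus\{0\}$ is $2/5$. Define a lattice of signature $(1,5)$ by
\[
\Lambda=\Z^2\oplus A_4,\qquad Q(a_1,a_2,u)=5a_1a_2-q(u),
\]
and put $\widetilde L=U\oplus\Lambda$. A \emph{root} will mean a vector $v\in\widetilde L^\vee$ with $Q(v)=-1/5$. Let $\Omega$ be either component of
\[
\{Z\in\widetilde L\otimes\C:\ Q(Z)=0,\ (Z,\overline Z)>0\}.
\]

\begin{thm}[Scheithauer \cite{Sch}, Gritsenko--Wang \cite{GW}]\label{Phi}
There is a holomorphic function $\Phi$ on $\Omega$, homogeneous of degree $-2$, which is invariant under all isometries of $\widetilde L$ that preserve $\Omega$ and act trivially on $\widetilde L^\vee/\widetilde L$. Its zero set is the union of the hyperplanes orthogonal to the roots.
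\end{thm}

This is \cite[Theorem 3.9]{GW}, together with the isomorphism $\widetilde L\cong2U\oplus A_4^\vee(-5)$ given in the remark which follows it.

\begin{defn}
An isometric embedding $M\to\Lambda$ is \emph{good} if no root in $\Lambda^\vee$ is orthogonal to its image.
\end{defn}

\begin{prop}\label{pullback}
If $M$ has a good embedding, then $\Gamma$ has a nonzero cusp form of weight two whose zeros all lie on curves $F_N$ with $5N\le D$.
\end{prop}

\begin{proof}
The embedding extends to $L=U\oplus M\to\widetilde L$, and $L^\perp$ is negative definite. For $v\in\widetilde L^\vee$, let $v_L\in L^\vee$ be its orthogonal projection. Extend $g\in\Gamma$ by the identity on $L^\perp$. Then $gv-v=gv_L-v_L\in L$, so $g$ preserves $\widetilde L$ and acts trivially on $\widetilde L^\vee/\widetilde L$. Choose $\Omega$ to contain $Z(\HH^2)$. By \eqref{period}, the function $f(z)=\Phi(Z(z))$ is a modular form of weight two for $\Gamma$.

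If $f(z)=0$, then $(Z(z),v_L)=0$ for some root $v$. Since the embedding is good, $v_L\ne0$. As $v_L$ is orthogonal to a positive plane in $L\otimes\mathbb R$, we have $-1/5\le Q(v_L)<0$. So $v_L$ is a multiple of a primitive vector $X$ with $Q(X)=-N/D$ and $5N\le D$, and $z\in\HH_X$. In particular $f$ is not identically zero.

It remains to see that $f$ is a cusp form. A cusp gives splittings $L=U\oplus M_1$ and $\widetilde L=U\oplus\Lambda_1$, with $M_1\subset\Lambda_1$. The lattices $\Lambda_1$ and $\Lambda$ have the same signature and the same discriminant form, on the group $(\Z/5)^3$. They are indefinite of rank six, so they are isomorphic by \cite[Corollary 1.13.3]{Nik}. In particular $\Lambda_1^\vee$ contains a root $v$, since $\Lambda^\vee$ contains $(1/5,-1/5,0)$.

Now expand $\Phi$ in a Fourier series on the tube domain of $\Lambda_1$. By the Koecher principle, the constant term is $\lim_{t\to\infty}\Phi(\sqrt{-1}\,ty)$ for any $y$ in the open positive cone. Taking $y\perp v$ shows that it is zero. Taking $y\in M_1$ shows that it is the constant term of $f$ at the given cusp.
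\end{proof}

We are left with a question on binary forms. Write $[n,b,-c]$ for the form $Q$ in a basis $x,y$ of $M$ with $Q(x)=n$, $(x,y)=b$ and $Q(y)=-c$. Thus $D=b^2+4nc$. The following computation is modeled on Conway's description of the Leech roots \cite{Con}.

\begin{lem}\label{criterion}
Let $Q=[n,b,-c]$ with $c>0$, and let $u,w\in A_4$ satisfy
\begin{equation}\label{cong}
q(w)=c,\qquad q(u)\equiv-n\pmod5,\qquad\langle u,w\rangle\equiv b\pmod5.
\end{equation}
Then $u,w$ define an embedding $M\to\Lambda$. If it is not good, there are an integer $a\ge1$ and a vector $\eta\in au+5A_4^\vee$ with
\[
q(\eta)=5-a^2n,\qquad\langle\eta,w\rangle=ab,\qquad a^2D\le20c.
\]
In particular, the embedding is good if $D>20c$.
\end{lem}

\begin{proof}
Define integers $\alpha,\beta$ by $5\alpha=n+q(u)$ and $5\beta=b-\langle u,w\rangle$. Then $x\mapsto(1,\alpha,u)$, $y\mapsto(0,\beta,-w)$ is an isometric embedding. A root orthogonal to its image has the form $(a/5,a^*/5,v)$, with $a,a^*\in\Z$, $v\in A_4^\vee$ and
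\[
5q(v)=aa^*+1,\qquad\langle u,v\rangle=a\alpha+a^*,\qquad\langle w,v\rangle=-a\beta.
\]
Since $q(v)\ne1/5$, we have $a\ne0$, and we may assume $a\ge1$. Put $\eta=au-5v$. Then
\[
q(\eta)=a^2(5\alpha-n)-5a(a\alpha+a^*)+5(aa^*+1)=5-a^2n,
\]
and $\langle\eta,w\rangle=a\langle u,w\rangle+5a\beta=ab$. The Cauchy--Schwarz inequality gives $a^2b^2\le4c(5-a^2n)$, that is, $a^2D\le20c$.
\end{proof}

\begin{lem}\label{solve}
Let $Q=[n,b,-c]$ with $c>0$. Then \eqref{cong} has a solution, except possibly when
\begin{equation}\label{bad}
5\mid b,\qquad5\mid c,\qquad n\equiv\pm1\pmod5,\qquad c\notin\{10,15,35\}.
\end{equation}
\end{lem}

\begin{proof}
The form $q$ makes $V=A_4/5A_4^\vee$ a nondegenerate quadratic space of dimension three over $\mathbb F_5$. We first find $w\in A_4$ with $q(w)=c$ and with nonzero image $\bar w\in V$.

The vectors of $A_4$ with last coordinate zero form a lattice isometric to $\{t\in\Z^3:t_1+t_2+t_3\text{ even}\}$, and such a vector lies in $5A_4^\vee$ only if it is divisible by $5$. Write $2c=4^eh$ with $4\nmid h$. If $h\not\equiv7\pmod8$, then $h$ is a sum of three squares without common factor, by the theorem of Legendre and Gauss. This gives $w$. If $h\equiv7\pmod8$, then $e\ge1$. We apply the same construction to $4^e(h-5)$ and add $2^{e-1}(1,1,1,1,-4)$.

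If $5\nmid c$, the plane $\bar w^\perp$ is nondegenerate and represents every element of $\mathbb F_5$, so $u$ exists. If $5\mid c$ and $5\nmid b$, choose $u$ with $\langle u,w\rangle\equiv b$, and adjust $q(u)$ by adding a multiple of $w$.

Finally let $5$ divide $b$ and $c$, so that $5\nmid n$. The square class represented by the line $\bar w^\perp/\langle\bar w\rangle$ depends only on the discriminant of $V$. The orthogonal vectors $(2,1,0,-1,-2)$ and $(0,-1,2,-1,0)$ show that this class is $\{\pm2\}$. This settles the case $n\equiv\pm2$. If $c=10,15,35$, we take instead
\[
w=(4,-1,-1,-1,-1),\quad(2,2,2,-3,-3),\quad(6,1,1,-4,-4).
\]
These vectors lie in $5A_4^\vee$, so any $u$ with $q(u)\equiv-n$ will do.
\end{proof}

Reduction theory now leaves only a short list of forms to be examined by hand.

\begin{prop}\label{good}
If $Y$ is neither $Y_{105}$ nor $Y_{120}$, then $M$ has a good embedding.
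\end{prop}

\begin{proof}
Let $-c$ be the largest negative value of $Q$. Thus any value greater than $-c$, taken at a nonzero vector, is positive. Choose a basis $x,y$ with $Q=[n,b,-c]$ and $0\le b\le c$. Then $n>0$, since $n\le-c$ would give $D<0$.

\emph{Case 1: $D\le20c$.} This means $b^2\le4c(5-n)$, so $n\le5$. Since $Q(x+y)=n+b-c$ exceeds $-c$, we have
\[
b\le c<n+b.
\]
If $n\nmid b$, put $j=\lceil b/n\rceil$. The same argument for $Q(jx-y)$ gives $c<j(nj-b)$. The solutions of these inequalities for which $D$ is a field discriminant are:
\begin{itemize}
\item $[1,b,-b]$ with $b=1,2,3,6,7,10,11,13,15$;
\item $[2,b,-b-1]$ with $b=0,2,4,6,8,10,12$;
\item $[3,b,-c]$ with $(b,c)=(0,1),(0,2),(1,1),(3,4),(3,5),(6,7),(9,11)$;
\item $[4,1,-1]$, $[4,1,-2]$, $[5,0,-2]$, $[5,0,-3]$.
\end{itemize}
By \eqref{rational} we discard those with $D\le17$. We also discard $[1,3,-3]$, $[3,0,-2]$, $[2,2,-3]$, $[4,1,-2]$ and $[1,6,-6]$, which represent $1$ or $4$ and have $D=21,24,28,33,60$. The other sixteen forms appear in the table below.

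\emph{Case 2: $D>20c$.} By Lemmas \ref{criterion} and \ref{solve}, we may assume \eqref{bad}. Subtract a multiple of $y$ from $x$ so that $Q(x)>0>Q(x-y)$, and call the new form $[n,b,-c]$ again. We still have $b\ge0$ and \eqref{bad}. In the basis $x,y-x$ we have
\[
Q=[n,\,b-2n,\,-c_1],\qquad c_1=c+b-n>0,\qquad5\nmid c_1.
\]
The two lemmas apply to this form if $D>20c_1$. Otherwise
\[
(b-10)^2\le4(5-n)(c+5),
\]
so $n\in\{1,4\}$. As before $c<n+b$, hence $c\le b$ because both are multiples of $5$. It follows that $b\le35$. Since $25\nmid D$, condition \eqref{bad} gives $c\in\{5,20,30\}$. The solutions with $D$ a field discriminant are
\[
[1,10,-5],\quad[4,5,-5],\quad[4,15,-5],\quad[1,25,-20],\quad[1,30,-30].
\]
The first two give $Y_{120}$ and $Y_{105}$. The third has $Q(4x-y)=-1$, against the choice of $c$. In the basis $x,y-x$, the last two become $[1,23,-44]$ and $[1,28,-59]$.

\emph{The eighteen remaining forms.} All have $D>5c$, so only $a=1$ can occur in Lemma \ref{criterion}. We choose $u$ according to $n$, and list all $\eta\in u+5A_4^\vee$ with $q(\eta)=5-n$. The list is easy to verify, since the coordinates of $\eta$ lie between $-2$ and $2$.
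\[
\begin{array}{c|l|l}
n&u&\eta\\\hline
1&(2,-2,0,0,0)&u,\ (-2,-1,1,1,1),\ (1,2,-1,-1,-1)\\
2&(2,-1,-1,0,0)&u,\ (-2,0,0,1,1)\\
3&(1,1,-1,-1,0)&u\\
5&(2,1,0,-1,-2)&\text{none}
\end{array}
\]
We then choose $w$ as follows.
\[
\begin{array}{r|l|l|l}
D&[n,b,-c]&w&\langle\eta,w\rangle\\\hline
77&[1,7,-7]&(0,-1,3,-2,0)&2,\ 2,\ -3\\
140&[1,10,-10]&(-1,-1,4,-1,-1)&0,\ 5,\ -5\\
165&[1,11,-11]&(-2,0,4,-1,-1)&-4,\ 6,\ -4\\
221&[1,13,-13]&(0,1,-4,3,0)&-2,\ -2,\ 3\\
285&[1,15,-15]&(2,2,2,-3,-3)&0,\ -10,\ 10\\
705&[1,23,-44]&(2,3,5,-5,-5)&-2,\ -12,\ 13\\
1020&[1,28,-59]&(0,1,8,-7,-2)&-2,\ -2,\ 3\\\hline
56&[2,4,-5]&(0,2,-1,1,-2)&-1,\ -1\\
92&[2,6,-7]&(0,-1,0,3,-2)&1,\ 1\\
136&[2,8,-9]&(0,-3,0,3,0)&3,\ 3\\
188&[2,10,-11]&(-1,-2,0,4,-1)&0,\ 5\\
248&[2,12,-13]&(0,3,0,-4,1)&-3,\ -3\\\hline
57&[3,3,-4]&(-2,0,0,0,2)&-2\\
69&[3,3,-5]&(1,-2,2,-1,0)&-2\\
120&[3,6,-7]&(3,-2,0,0,-1)&1\\
213&[3,9,-11]&(4,-2,-1,-1,0)&4\\\hline
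40&[5,0,-2]&(1,-1,0,-1,1)&\text{none}\\
60&[5,0,-3]&(0,-1,2,-1,0)&\text{none}
\end{array}
\]
In each row \eqref{cong} holds, and $b$ does not appear in the last column. By Lemma \ref{criterion}, all these embeddings are good.
\end{proof}

For the last two surfaces we return to the Toledo invariant. By \eqref{KY}, the Toledo invariants of the components of an effective canonical divisor, counted with multiplicity, add up to $4\zeta_\K(-1)$. Once known components account for this total, the others must be resolution curves. We use the values $p_g(Y_{105})=1$ and $p_g(Y_{120})=2$ from \cite{HZ77}. Siegel's formula gives $\zeta_\K(-1)=6$ and $17/3$ respectively.

\begin{prop}\label{two}
The surface $Y_{105}$ has an effective canonical divisor supported on basic curves and resolution curves. The surface $Y_{120}$ has one supported on basic curves, resolution curves and $F_6$.
\end{prop}

\begin{proof}
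On $Y_{105}$, Proposition \ref{basic}, Lemma \ref{count} and \eqref{R} give
\[
\LL\cdot R=4\cdot4\cdot\tfrac13+4\cdot1\cdot2+4\cdot2\cdot\tfrac43=24=4\zeta_\K(-1).
\]
The three terms come from $F_1$, $F_4$ and $F_9$. This proves the first assertion. On $Y_{120}$ the same count gives
\[
\LL\cdot R=4\cdot4\cdot\tfrac13+2\cdot2\cdot1+4\cdot1\cdot\tfrac43=4\zeta_\K(-1)-8.
\]
Let $C$ be the component of $F_6$ with the cusp $\mu=6+\sqrt{30}$, $k=1$. By Lemma \ref{group} its group is $\Gamma_0(6)$. So $g=e_2=e_3=0$, $s=4$ and $T(C)=4$.

All four cusps have type $(6,1)$, and $(\mu)$ is the only ideal of norm $6$. The points $1$, $\mu$ and $2\mu-1=11+2\sqrt{30}$ are consecutive on the boundary of the convex hull. Hence $\delta(C)=0$, and $C$ meets four distinct curves $S_i$ with $b_i=2$. These curves have canonical degree zero, and so does $C$ by Proposition \ref{degree}. Adjunction gives $C^2\ge-2$.

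As $p_g=2$, there is a canonical divisor $R+G'$ with $G'$ effective and passing through a point of $C$. The degree of $G'$ on $C$, and on each of the four curves $S_i$, is at most zero. So $G'$ contains $C$, say with multiplicity $a$, and therefore it contains the four curves as well. Now $0\ge G'\cdot C\ge-2a+4$ gives $a\ge2$. Since $2T(C)=8$, the effective divisor $G'-2C$ consists of resolution curves.
\end{proof}

Together, these results prove van der Geer's conjecture, with integral coefficients and with a bound on $N$.

\begin{thm}\label{canonical}
Every non-rational Hilbert modular surface has an effective canonical divisor whose components are resolution curves and components of curves $F_N$ with $5N\le D$.
\end{thm}

\begin{proof}
For $Y_{105}$ and $Y_{120}$ this is Proposition \ref{two}. In all other cases, Propositions \ref{good} and \ref{pullback} give a cusp form $f$, and we take the divisor of $f\,dz_1\wedge dz_2$ on $Y$.
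\end{proof}

\section{Minimal models of Hilbert modular surfaces}\label{final}

The minimality conjecture follows by combining the last two sections.

\begin{thm}\label{main}
Let $Y$ be a non-rational Hilbert modular surface, of any discriminant and any genus. Then the surface $Y^0$ of Definition \ref{Y0} is the minimal model of $Y$.
\end{thm}

\begin{proof}
Let $G$ be the canonical divisor of Theorem \ref{canonical}. On $Y_{105}$ we take the one from Proposition \ref{two}, whose modular components all lie in $R$. The divisor $G-R$ is effective and linearly equivalent to $\pi^*K_{Y^0}$. It has degree zero on the curves contracted by $\pi$. By Proposition \ref{nef}, it has non-negative degree on all its other components. Hence it is nef. So $K_{Y^0}$ is nef, and $Y^0$ is minimal.
\end{proof}

In particular, we obtain all the exceptional curves of $Y$ itself.

\begin{cor}
The exceptional curves on a non-rational Hilbert modular surface are the components of $F_1,F_2,F_3,F_4$, together with the components of $F_9$ if $3\mid D$.
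\end{cor}

\begin{proof}
These curves are exceptional by Proposition \ref{basic}. By Theorem \ref{main}, any exceptional curve lies in $R$. The other components of $R$ have self-intersection $-2$ or $-3$.
\end{proof}

We end with a consequence in higher level. Burgos Gil and Pacetti derived it from van der Geer's conjecture, in order to improve their Hecke and Sturm bounds for Hilbert modular forms.

\begin{cor}
Assume that $Y$ is not rational. For every integer $n\ge3$, the minimal resolution of the compactified quotient of $\HH^2$ by the principal congruence subgroup of level $n$ in $\Gamma$ is a minimal surface of general type.
\end{cor}

\begin{proof}
This is proved in \cite[Theorem 2.11 and the summary following it]{BP}, under the hypothesis that \cite[Conjecture VII.7.13]{vdG} holds for $Y$. Theorem \ref{canonical} supplies that hypothesis.
\end{proof}

\end{document}
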